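\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\def\rr{{\mathbb R}}
\def\zz{{\mathbb Z}}
\def\nn{{\mathbb N}}
\def\cx{{\mathcal X}}
\def\cy{{\mathcal Y}}
\def\cv{{\mathcal V}}
\def\cR{{\mathcal R}}
\def\dz{\delta}
\def\ez{\varepsilon}
\def\gz{\gamma}
\def\oz{\omega}
\def\vz{\varphi}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\def\la{\langle}
\def\ra{\rangle}
\def\hon{H^1_{\rm at}}
\def\bmo{{\rm BMO}}
\def\cz{{\rm CZ}}
\def\dist{\mathop{\rm dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Transference of Calder\'on--Zygmund Theory between
Spaces of Homogeneous Type via Splines
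\footnotetext{2020 {\it Mathematics Subject Classification}.
Primary 42B20; Secondary 42B30, 42B35, 30L99.
\endgraf {\it Key words and phrases}. space of homogeneous type,
transference, Calder\'on--Zygmund operator, Hardy space, BMO,
Muckenhoupt weight, spline function.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1.2cm}

\begin{center}
\begin{minipage}{12cm}
{\small {\bf Abstract}\quad Let $\cx$ and $\cy$ be any two unbounded
non-atomic spaces of homogeneous type. We construct a measure preserving
map $\pi:\cy\to\cx$ such that composition with $\pi$ preserves the atomic
Hardy space, BMO and the Muckenhoupt constants, and such that the
Calder\'on--Zygmund operators on $\cx$ are exactly the compressions along
$\pi$ of the Calder\'on--Zygmund operators on $\cy$. A distributional
inequality extends this correspondence to weak type estimates. Thus a
weighted or commutator estimate for the Calder\'on--Zygmund class on the
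real line holds on every such space, with the same dependence on the
weights and symbols, and conversely. In particular, the matrix $A_2$
conjecture and the $A_1$ conjecture fail on every such space, with the same
optimal rates as on the line.}
\end{minipage}
\end{center}

\section{Introduction}\label{s1}

The Hardy space $H^1$, the space BMO, the Muckenhoupt weights and the
Calder\'on--Zygmund operators were first studied on Euclidean spaces.
Since the work of Coifman and Weiss \cite{cw77}, their natural setting has
been a space of homogeneous type, and Euclidean theorems have been carried
to this setting one at a time.

The products of functions in $H^1$ and BMO are a typical case. They were
introduced in \cite{bijz}. Bonami, Grellier and Ky \cite{bgk} found their
bilinear decomposition, from which Ky \cite{k13} derived endpoint estimates
for commutators. Fu, Yang and Liang \cite{fyl} then proved the decomposition
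on spaces of homogeneous type, using the splines and wavelets of Auscher and
Hyt\"onen \cite{ah13}, and the commutator estimates followed in \cite{lcfy}.
Similarly, Hyt\"onen's $A_2$ theorem \cite{h12} was extended in \cite{nrv}.
Each time, the proof had to be redone. Examples are harder to move than
proofs: those of \cite{lno} and \cite{dptv}, which determine the optimal
$A_1$ and matrix $A_2$ bounds, are built on the real line.

This raises the question whether the Calder\'on--Zygmund theory depends on
the underlying space at all. We show that it does not: each space carries
the theory of every other one as a factor.

Let us describe the closest earlier results. Dyadic cubes \cite{c90,hk12},
wavelets \cite{ah13} and dyadic representations \cite{mp,nrv} reduce a
problem on $\cx$ to a discrete problem which still depends on $\cx$.
M\"uller \cite{m90}, following Maurey \cite{ma80}, determined $\hon(\cx)$ up
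to Banach space isomorphism. Such isomorphisms do not respect pointwise
products, and so give no information on weights or commutators. The
transference of Bourgain \cite{b83} and the remodeling of Nazarov (see
\cite{kt,dptv}) move dyadic examples to the circle or the line. Stolyarov
and Zatitskiy \cite{sz} use a related construction for the distributions of
BMO functions and $A_p$ weights; see also \cite{kkn} for general
filtrations. We know of no earlier result which obtains the class of
Calder\'on--Zygmund operators on one space from that on another, even for
the passage from $\rr$ to $\rr^2$.

A \emph{metric measure space of homogeneous type} is a metric space
$(\cx,d)$ with a Borel measure $\mu$ such that
$0<\mu(B(x,2r))\le C\mu(B(x,r))<\infty$ for all $x$ and $r$. As in
\cite{fyl}, we consider only unbounded spaces without atoms. The
\emph{measure distance} of two points is the infimum of the measures of the
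balls containing both. By Mac\'ias and Segovia \cite[Theorems 2 and 3]{ms},
some power of it is comparable to a metric for which
\begin{equation}\label{reg}
\mu(B(x,r))\sim r^D\qquad\text{for all }x\in\cx,\ r\in(0,\infty),
\end{equation}
with a fixed $D\in(0,\infty)$. Every ball of either metric lies in a ball of
the other with comparable measure, so the classes in Definition \ref{d1}
below are the same for both. They are also unchanged by completion. We
therefore use the new metric and assume that it is complete. A space
normalized in this way is called \emph{admissible}.

\begin{definition}\label{d1}
Let $\la f\ra_B$ be the average of $f$ over $B$, and let $M$ be the
uncentered Hardy--Littlewood maximal operator. With suprema over all balls,
let
$$
\|b\|_{\bmo(\cx)}:=\sup_B\la|b-\la b\ra_B|\ra_B,\qquad
[w]_{A_p}:=\sup_B\la w\ra_B\la w^{-1/(p-1)}\ra_B^{p-1}
$$
for $p\in(1,\infty)$, and
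$[w]_{A_1}:=\sup_B\la w\ra_B\|w^{-1}\|_{L^\infty(B)}$. For a matrix weight
$W$, let $[W]_{A_2}:=\sup_B\|\la W\ra_B^{1/2}\la W^{-1}\ra_B^{1/2}\|^2$ and
$\|f\|_{L^2(W)}:=\|W^{1/2}f\|_{L^2}$. An \emph{atom} is a function with
integral zero, supported in a ball $B$ and bounded by $1/\mu(B)$. The space
$\hon(\cx)$ consists of the sums $\sum_j\lambda_ja_j$ of multiples of atoms
with $\sum_j|\lambda_j|<\infty$, with the usual infimum norm.
\end{definition}

\begin{definition}\label{d2}
Let $\ez\in(0,1]$. A bounded operator $T$ on $L^2(\cx)$ belongs to
$\cz_\ez(\cx)$ if
$$
\la Tf,g\ra=\iint K(x,z)f(z)g(x)\,d\mu(z)\,d\mu(x)
$$
for all $f,g\in L^2(\cx)$ with disjoint compact supports, where
$|K(x,z)|\le A\,d(x,z)^{-D}$ and, whenever $d(x,x')\le d(x,z)/2$,
$$
|K(x,z)-K(x',z)|+|K(z,x)-K(z,x')|\le A\frac{d(x,x')^\ez}{d(x,z)^{D+\ez}}.
$$
The norm $\|T\|_{\cz_\ez}$ is the operator norm plus the least such $A$.
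\end{definition}

By the doubling condition, the union of these classes contains all operators
that are Calder\'on--Zygmund for the original metric, in the sense of
\cite{ah13,fyl}, and bounded on $L^2(\cx)$.

Let $\pi:(\cy,\nu)\to(\cx,\mu)$ be \emph{measure preserving}, that is,
$\pi_*\nu=\mu$. Define
$$
Jf:=f\circ\pi\qquad\text{and}\qquad EF:=\frac{d\pi_*(F\nu)}{d\mu}.
$$
Thus $E$ is the conditional expectation given $\pi$. It is the adjoint of
$J$, and
\begin{equation}\label{mod}
EJf=f,\qquad J(fg)=Jf\cdot Jg,\qquad E(Jg\cdot F)=g\,EF.
\end{equation}

Our main result is the following.

\begin{theorem}\label{main}
Let $(\cx,\mu)$ and $(\cy,\nu)$ be admissible spaces. There is a measure
preserving Borel map $\pi:\cy\to\cx$ with the following properties.
\begin{enumerate}
\item[\rm(i)] For each ball $B\subset\cy$ there is a ball $B'\subset\cx$,
containing $\pi(y)$ for almost every $y\in B$, such that
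$\la Jh\ra_B\le C\la h\ra_{B'}$ for all $h\ge0$. For each ball
$B'\subset\cx$ there is a ball $B\subset\cy$ such that
$\la h\ra_{B'}\le C\la Jh\ra_B$ for all $h\ge0$. Hence $M(Jf)\le CJ(Mf)$
and, for $p\in[1,\infty)$,
$$
\|Jb\|_{\bmo(\cy)}\sim\|b\|_{\bmo(\cx)},\quad
[Jw]_{A_p}\sim[w]_{A_p},\quad [JW]_{A_2}\sim[W]_{A_2}.
$$

\item[\rm(ii)] Both $J:\hon(\cx)\to\hon(\cy)$ and $E:\hon(\cy)\to\hon(\cx)$
are bounded.

\item[\rm(iii)] For each $\ez\in(0,1]$ there is $\gz\in(0,1]$ such that
every $T\in\cz_\ez(\cx)$ can be written as
$$
T=ESJ\qquad\text{with}\qquad \|S\|_{\cz_\gz(\cy)}\le C\|T\|_{\cz_\ez(\cx)}.
$$
Conversely, $\|ESJ\|_{\cz_\gz(\cx)}\le C\|S\|_{\cz_\ez(\cy)}$ for every
$S\in\cz_\ez(\cy)$.

\item[\rm(iv)] For every $T\in\cz_\ez(\cx)$ there is a random operator
$S^\xi$, with $\|S^\xi\|_{\cz_\gz(\cy)}\le C\|T\|_{\cz_\ez(\cx)}$ for all
$\xi$, such that
$$
\int_{\{|\sum_j g_jTf_j|>t\}}w\,d\mu\le
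C\,{\mathbb E}\int_{\{|\sum_j Jg_j\cdot S^\xi Jf_j|>t/C\}}Jw\,d\nu
$$
for all $t>0$, all $f_1,\dots,f_m\in L^2(\cx)$, all measurable
$g_1,\dots,g_m$ and all measurable $w\ge0$.
\end{enumerate}
The constants depend only on the two spaces and, where relevant, on $p$ and
$\ez$.
\end{theorem}

By (iii) and \eqref{mod}, we have $[b,T]=E[Jb,S]J$, and likewise for
iterated commutators. Since $E$ is a contraction on weighted, matrix
weighted and Banach space valued $L^p$ spaces for $p\ge1$, estimates in
these spaces pass from $\cy$ to $\cx$. Part (iv) does the same for
$L^{1,\infty}$ and other quasi-norms, for which $E$ is unbounded.

For $\cy=\rr$, parts (i) and (ii) connect every admissible space with
complex function theory. Let $H$ be the Hilbert transform.

\begin{corollary}\label{c1}
For every admissible $\cx$ there is a measure preserving map
$\pi:\rr\to\cx$ such that, for all $f\in L^1(\cx)$,
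$$
\|f\|_{\hon(\cx)}\sim\|f\|_{L^1(\cx)}+\|H(f\circ\pi)\|_{L^1(\rr)}.
$$
Moreover, $w\in A_2(\cx)$ if and only if $w\circ\pi$ satisfies the
Helson--Szeg\H{o} condition.
\end{corollary}

The next corollary gives a few samples of transference in both directions.

\begin{corollary}\label{c2}
Let $\cx$ be admissible and $T\in\cz_\ez(\cx)$. For $f\in L^2$, $w\in A_1$,
$v\in\bigcup_pA_p$, $b\in L^\infty$ and matrix weights $W$ of a fixed size,
\begin{align}
\|Tf\|_{L^2(W)}&\le C[W]_{A_2}^{3/2}\|f\|_{L^2(W)},\label{e1}\\
\|Tf\|_{L^{1,\infty}(w)}&\le C[w]_{A_1}\log(e+[w]_{A_1})\|f\|_{L^1(w)},
\label{e2}\\
\|v^{-1}Tf\|_{L^{1,\infty}(wv)}&\le C_{(w,v)}\|f\|_{L^1(w)},\label{e3}\\
\|[b,T]f\|_{L^{1,\infty}(\cx)}&\le C\|b\|_{\bmo(\cx)}\|f\|_{\hon(\cx)}.
\label{e4}
\end{align}
The first two bounds are optimal on every admissible $\cx$. More precisely,
there are $\gz>0$ and $S\in\cz_\gz(\cx)$ such that, for all large $t$ and
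with $W$ of size $2\times2$,
$$
\sup_{[W]_{A_2}\le t}\|S\|_{L^2(W)\to L^2(W)}\gs t^{3/2},\qquad
\sup_{\substack{[w]_{A_1}\le t\\ \|T\|_{\cz_\gz}\le1}}
\|T\|_{L^1(w)\to L^{1,\infty}(w)}\gs t\log t .
$$
\end{corollary}

Some of these upper bounds have direct proofs on $\cx$; for instance,
\eqref{e4} was deduced from \cite{fyl} in \cite{lcfy}. Here they follow from
the one-dimensional statements alone. As far as we know, the lower bounds
are new in this generality.

The proof of Theorem \ref{main} has three steps. First, we read the
refinement equation of splines on $\cx$ as a Markov chain whose paths
converge to points of $\cx$. The probabilistic construction of splines is an
idea of \cite{ah13}; we use a simplified version. Second, we let $\cy$
simulate this chain by an iterated Whitney decomposition, in the spirit of
remodeling. This defines $\pi$ and gives (i) and (ii). Third, we expand $T$
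into operators on the paths of the chain, in analogy with \cite{bcr,h12},
and copy them to $\cy$.

The difficulty lies in the third step. The map $\pi$ is in general very
discontinuous, for instance when $\cy=\rr$ and $\cx$ is a Cantor set, while
the kernel of $S$ has to be H\"older continuous. Ordinary smoothing destroys
the identity $T=ESJ$. We smooth instead with Cantor functions. These are
H\"older continuous but locally constant almost everywhere, and so the
smoothing can be made invisible to $E$ (see Lemmas \ref{cut} and
\ref{smooth}).

\begin{remark}\label{scope}
(i) The exponent $\gz$ is in general smaller than $\ez$, and $S$ is not a
convolution operator. So the upper bounds that transfer are those valid for
the whole Calder\'on--Zygmund class, with every H\"older exponent.

(ii) The smoothness of $S$ refers to the measure distance on $\cy$. If the
original metric of $\cy$ has the reverse doubling property, this implies
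smoothness for that metric too.

(iii) We do not treat multilinear operators, and we do not claim that $E$ is
bounded on spaces which are not locally convex. In particular, the
$H^{\log}$ decomposition of \cite{fyl} is not deduced here from \cite{bgk},
although its application \eqref{e4} is deduced from \cite{k13}.
\end{remark}

Section \ref{s2} contains the splines on $\cx$ and the cubes on $\cy$. In
Section \ref{s3} we construct $\pi$ and prove (i) and (ii) of Theorem
\ref{main}. Section \ref{s4} gives the $L^2(\cy)$ estimates for the model
operators, and Section \ref{s5} completes the proofs.

We write $\la f,g\ra:=\int fg$, and $\chi_A$ for the characteristic function
of $A$. The metrics of both spaces are denoted by $d$, and $D'$ is the
exponent in \eqref{reg} for $\cy$. The symbols $\ls$, $\gs$ and $\sim$ hide
positive constants depending only on the two spaces, on the H\"older
exponents and on a parameter $\dz$, which is fixed in terms of the spaces.
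We say explicitly when a constant is independent of $\dz$.

\section{Preliminaries}\label{s2}

Fix $x_0\in\cx$ and a small $\dz\in(0,1/20]$. For $k\in\zz$, let $\cv_k$ be
a maximal $\dz^k$-separated subset of $\cx$ containing $x_0$. Its elements
are the \emph{nodes of level $k$}. Nodes of different levels are regarded as
different, and $o_k$ denotes $x_0$ as a node of level $k$.

The only \emph{parent} of $o_{k+1}$ is $o_k$. The parents of any other
$v\in\cv_{k+1}$ are the $u\in\cv_k$ with $d(u,v)<2\dz^k$. A node is a
\emph{child} of each of its parents. Every node has between $1$ and $N$
parents, where $N\ge2$ is independent of $\dz$.

The \emph{upward chain} moves from a node to one of its parents, chosen
uniformly. For $u\in\cv_k$ and $v$ of level at least $k$, let $p(u|v)$ be
the probability that the chain started at $v$ visits $u$. Summing the
lengths of the steps gives
\begin{equation}\label{near}
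p(u|v)>0\quad\Longrightarrow\quad d(u,v)\le3\dz^k .
\end{equation}
For $z\in\cx$, choose $u_k(z)\in\cv_k$ with $d(z,u_k(z))<\dz^k$, taking
$o_k$ whenever possible. Then every $v\in\cv_{k+1}$ with $d(v,z)<\dz^k$ is a
child of $u_k(z)$. Also $u_k(u)=u$ for $u\in\cv_k$.

\begin{lemma}\label{couple}
Let $z\in\cx$ and $k\in\zz$.

{\rm(i)} If $v$ has level greater than $k$ and $d(v,z)\le\dz^k/2$, then
$p(u_k(z)|v)\ge1/N$.

{\rm(ii)} If $l\ge k$, and $v,v'$ have levels at least $l$ and lie within
$3\dz^l$ of $z$, then
$$\sum_{u\in\cv_k}|p(u|v)-p(u|v')|\le2(1-1/N)^{l-k}.$$
\end{lemma}

\begin{proof}
In (i), the position of the chain at level $k+1$ is within
$\dz^k/2+3\dz^{k+1}<\dz^k$ of $z$, and hence is a child of $u_k(z)$. In
(ii), at each level $j+1\le l$ both chains are within $6\dz^{j+1}<\dz^j$ of
$z$. We can thus couple them so that both move to $u_j(z)$ with probability
at least $1/N$, and so that they stay together once they meet.
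\end{proof}

For $u\in\cv_k$, define the \emph{spline}
$s_u(x):=\lim_{l\to\infty}p(u|u_l(x))$. The limit exists by Lemma
\ref{couple}(ii). Let $m_u:=\int s_u\,d\mu$ and $B_u:=B(u,4\dz^k)$.

\begin{proposition}\label{spl}
There is $\eta\in(0,1]$ such that, for $u\in\cv_k$ and $l\ge k$:
\begin{enumerate}
\item[\rm(i)] $\sum_{u'\in\cv_k}s_{u'}=1$,
$s_u=\sum_{v\in\cv_l}p(u|v)s_v$, and $s_u(x)=0$ if $d(x,u)>3\dz^k$;
\item[\rm(ii)] $s_{u_k(z)}\ge1/N$ on $B(z,\dz^k/2)$ for every $z$, and
$m_u\sim\dz^{kD}$ with constants independent of $\dz$;
\item[\rm(iii)] $|s_u(x)-s_u(x')|\ls[d(x,x')/\dz^k]^\eta$;
\item[\rm(iv)] $p(o_j|u)\to1$ as $j\to-\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from the Markov property and \eqref{near}. Part (ii)
follows from Lemma \ref{couple}(i), from $u_k(u)=u$ and from \eqref{reg}. If
$d(x,x')\le\dz^l$, then Lemma \ref{couple}(ii) with $z=x$ gives
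$|s_u(x)-s_u(x')|\le2(1-1/N)^{l-k}$, which proves (iii). For (iv), apply
Lemma \ref{couple}(ii) with $z=x_0$ to the nodes $u$ and $o_k$, and use
$p(o_j|o_k)=1$.
\end{proof}

We now reverse the chain. Let
$$
\sigma_u:=s_u/m_u,\qquad f_u:=\la f,\sigma_u\ra,\qquad
q(u,v):=p(u|v)m_v/m_u .
$$
Then $\sigma_u=\sum_{v\in\cv_l}q(u,v)\sigma_v$, and the $q(u,v)$ are the
transition probabilities of a \emph{downward chain}. If $v$ is a child of
$u$, then $q(u,v)\sim\dz^D$ with constants independent of $\dz$. We take
$\dz$ so small that these numbers are at most $1/2$.

Let $\Omega_n(u)$ be the set of paths $\oz=(\oz_0,\dots,\oz_n)$ such that
$\oz_0=u$ and each $\oz_j$ is a child of $\oz_{j-1}$. It carries the
probability $q(\oz):=\prod_jq(\oz_{j-1},\oz_j)$. For a function $\vz$ on
$\Omega_n(u)$, put
$$
[\vz,f]_u:=\sum_{\oz\in\Omega_n(u)}q(\oz)\vz(\oz)f_{\oz_n}.
$$
The \emph{mean} of $\vz$ is $[\vz,1]_u$. If $v$ lies $j\le n$ levels below
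$u$, then
\begin{equation}\label{ind}
[\chi_{\{\oz_j=v\}},f]_u=q(u,v)f_v .
\end{equation}

An \emph{edge of level $k$} is a pair $e=(\alpha,\beta)$, where
$\alpha\in\cv_k$ and $\beta$ is a child of $\alpha$. Put
$m_e:=m_\alpha q(\alpha,\beta)$ and $h_e:=\sigma_\beta-\sigma_\alpha$, so
that $\int h_e\,d\mu=0$. Let $P_kf:=\sum_{u\in\cv_k}f_us_u$.

\begin{lemma}\label{frame}
For $f\in L^2(\cx)$, $P_kf$ tends in $L^2(\cx)$ to $f$ as $k\to\infty$ and
to $0$ as $k\to-\infty$. Moreover,
$$
(P_{k+1}-P_k)f=\sum_{e\text{ of level }k}m_e\la f,h_e\ra h_e,\qquad
\|f\|_{L^2(\cx)}^2=\sum_em_e|\la f,h_e\ra|^2 .
$$
\end{lemma}

\begin{proof}
The kernel of $P_k$ is symmetric and non-negative, with integral $1$. It is
$O(\dz^{-kD})$ and vanishes at distances greater than $6\dz^k$. This gives
the two limits. Since $\sum_\alpha m_{(\alpha,\beta)}=m_\beta$,
$\sum_\beta m_{(\alpha,\beta)}=m_\alpha$ and
$\sum_\beta m_{(\alpha,\beta)}f_\beta=m_\alpha f_\alpha$, we have
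$$
\sum_{e\text{ of level }k}m_e(f_\beta-f_\alpha)(g_\beta-g_\alpha)
=\sum_{\beta\in\cv_{k+1}}m_\beta f_\beta g_\beta
-\sum_{\alpha\in\cv_k}m_\alpha f_\alpha g_\alpha .
$$
This is the first identity, and the second follows by summing over $k$.
\end{proof}

On $\cy$ we use the cubes of Christ \cite[Theorem 11]{c90}.

\begin{theorem}\label{christ}
There are $\kappa,c_0\in(0,1)$, $\lambda\in(0,D')$, $C_1>0$ and families of
open subsets of $\cy$, the cubes of generation $j\in\zz$, with the following
properties. The cubes of one generation are disjoint and cover almost all of
$\cy$. Each cube lies in one cube of the preceding generation. A cube $R$ of
generation $j$ has size $\ell_R:=C_1\kappa^j$ and a center $y_R$ such that,
for all $t>0$,
\begin{equation}\label{block}
\begin{gathered}
B(y_R,c_0\ell_R)\subset R,\qquad {\rm diam}\,R\le\ell_R,\\
\nu(\{y\in R:\ \dist(y,\cy\setminus R)\le t\ell_R\})\ls t^\lambda\nu(R).
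\end{gathered}
\end{equation}
\end{theorem}

A cube $Q$ can be cut in any prescribed proportions. Assign to each subcube
$Q'$ a half-open interval $I_{Q'}\subset[0,\nu(Q))$ of length $\nu(Q')$, so
that the intervals of the next generation inside $Q'$ partition $I_{Q'}$.
For an interval $I\subset[0,\nu(Q))$, let $Q[I]$ be the union of the maximal
subcubes $Q'$ with $I_{Q'}\subset I$. In each generation, at most two
intervals $I_{Q'}$ meet $I$ without being contained in it. Therefore
$\nu(Q[I])=|I|$, and $Q[I]$ consists of boundedly many maximal subcubes of
each generation. Those of size less than $t\ell_Q$ have total measure
$O(t^{D'}\nu(Q))$.

\section{Transference of $\hon$, BMO and Weights}\label{s3}

We first construct an exhaustion of $\cy$ by open sets $Y_k$ with
$\nu(Y_k)=m_{o_k}$. Fix $y_0\in\cy$ and $c>0$ such that
$\nu(B(y_0,2cr))\le r^{D'}$ for all $r$. Let $r_k:=m_{o_k}^{1/D'}$. List the
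cubes with size in $(\kappa cr_k,cr_k]$ by increasing distance from $y_0$.
Take whole cubes as long as their total measure is at most $m_{o_k}$, and
make up the remaining measure by a set $Q[I]$ in the next cube. Finally add
$B(y_0,cr_k)$, which changes the union only by a null set. Call the result
$Y_k$.

The set $Y_k$ satisfies \eqref{block}, with a smaller $c_0$, with center
$y_0$ and with size $\ell_{Y_k}$ a fixed multiple of $r_k$. Indeed, it
consists, up to a null set, of boundedly many cubes $Q$ of each generation
with $\ell_Q\ls\ell_{Y_k}$. So its boundary layer has measure
$\ls\sum_Q(t\ell_{Y_k}/\ell_Q)^\lambda\ell_Q^{D'}\ls t^\lambda\nu(Y_k)$.
All these constants are independent of $\dz$.

\begin{lemma}\label{cut}
There is $c_1\in(0,c_0/9]$, independent of $\dz$, with the following
property. If $R$ is a cube or one of the sets $Y_k$, then there is a
function $\theta_R$ which vanishes outside $R$, equals $1$ on
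$B(y_R,c_1\ell_R)$, and satisfies
$$
0\le\theta_R\ls1,\qquad\int\theta_R\,d\nu=\nu(R),\qquad
|\theta_R(y)-\theta_R(y')|\ls[d(y,y')/\ell_R]^{1/2}
$$
and, for $t\in(0,1]$,
$$
\nu(\{y:\ \theta_R\text{ is not constant on }B(y,t\ell_R)\})
\ls t^{1/3}\nu(R).
$$
\end{lemma}

\begin{proof}
Let $\mathfrak c$ be the Cantor function, extended by $0$ on the left and by
$1$ on the right. It is H\"older continuous of order $\log2/\log3>1/2$. For
$r>0$ and $\tau\in[1,2]$, put
$$\phi_r(y):=1-\mathfrak c(d(y,y_R)/r-\tau).$$
This function is $1$ on $B(y_R,r)$ and $0$ outside $B(y_R,3r)$.

For $j\ge0$, let $A_j(\tau)$ be the set of $y$ for which $d(y,y_R)/r-\tau$
is within $2^{-j}$ of the Cantor set. If $y\notin A_j(\tau)$, then $\phi_r$
is constant on $B(y,2^{-j}r)$. By the Fubini theorem,
$$\int_1^2\nu(A_j(\tau))\,d\tau\ls2^{-j(1-\log2/\log3)}r^{D'}.$$
Since $1-\log2/\log3>1/3$, we can choose $\tau$ such that
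$\sum_j2^{j/3}\nu(A_j(\tau))\ls r^{D'}$.

Now let $r:=c_0\ell_R/3$ and $r':=c_1\ell_R$, where $c_1\le c_0/9$ is so
small that $\nu(B(y_R,3r'))\le\nu(B(y_R,r))/2$. Then $\phi_r-\phi_{r'}$ is
non-negative and has integral comparable to $\nu(R)$. Put
$\theta_R:=\phi_r+L(\phi_r-\phi_{r'})$, where $L$ is chosen so that the
integral is $\nu(R)$. Then $0\le L\ls1$, and all the assertions follow.
\end{proof}

By Proposition \ref{spl}(ii), we can now \emph{fix} $\dz$ so small that
$\ell_{Y_{k+1}}\le c_1\ell_{Y_k}/2$ for all $k$. Then $\theta_{Y_k}=1$ on
$Y_{k+1}$, and $Y_k$ increases to $\cy$ as $k\to-\infty$.

Next we define \emph{cells}. A cell of level $k$ is a cube or the set $Y_k$,
together with a \emph{label} in $\cv_k$. Each $Y_k$ is a cell with label
$o_k$. The other cells arise by repeating the following subdivision.

Let $R$ be a cell of level $k$ with label $u$. If $R=Y_k$, then
$R^*:=Y_{k+1}$ is declared a child of $R$; otherwise $R^*:=\emptyset$. The
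\emph{pieces} of $R$ are the maximal cubes $Q\subset R\setminus R^*$ on
which $\theta_R$ is constant and which satisfy
\begin{equation}\label{whit}
\ell_Q\le\min\{\ell_R/2,\ \dist(Q,\cy\setminus R)\}.
\end{equation}
Cut each piece $Q$ into sets $Q[I_v]$, one for each child $v\ne o_{k+1}$ of
$u$, with measures proportional to $q(u,v)$. The maximal subcubes forming
$Q[I_v]$ are children of $R$. They are cells of level $k+1$ with label $v$.

\begin{lemma}\label{cells}
After decreasing $\lambda$, the following holds for every cell $R$ with
label $u$.

{\rm(i)} The children of $R$ are disjoint, cover almost all of $R$, and
satisfy \eqref{whit}. Those of size less than $t\ell_R$ have total measure
$O(t^\lambda\nu(R))$.

{\rm(ii)} The function $\theta_R$ is constant on each child. The union $R_v$
of the children with label $v$ satisfies
$\int_{R_v}\theta_R\,d\nu=\nu(R_v)=q(u,v)\nu(R)$.
\end{lemma}

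\begin{proof}
Let $t$ be small, let $y\in R\setminus R^*$, and let $Q$ be the cube
containing $y$ with size in $[t\ell_R,t\ell_R/\kappa)$. Then $Q$ lies in a
piece unless one of three things happens: $y$ is within $2t\ell_R/\kappa$ of
$\cy\setminus R$; $\theta_R$ is not constant on $B(y,2t\ell_R/\kappa)$; or
$Q$ meets $R^*$ without being contained in it. The last case concerns at
most two cubes, by the construction of $Y_{k+1}$. By \eqref{block} and Lemma
\ref{cut}, the pieces of size at least $t\ell_R$ thus cover $R\setminus R^*$
up to a set of measure $O(t^{\min\{\lambda,1/3\}}\nu(R))$.

Apply this with $\sqrt t$ in place of $t$. In a piece of size at least
$\sqrt t\,\ell_R$, the children of size less than $t\ell_R$ occupy a
proportion $O(t^{D'/2})$. This proves (i); the child $Y_{k+1}$ satisfies
\eqref{whit} by the choice of $\dz$.

For (ii), note that $\nu(Y_{k+1})=q(o_k,o_{k+1})\nu(Y_k)$. Since
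$\theta_R=1$ on $R^*$, its average over $R\setminus R^*$ is $1$. As
$\theta_R$ is constant on each piece, and all pieces are cut in the same
proportions, (ii) follows.
\end{proof}

Let $\cR_k$ be the family of cells of level $k$, and $\cR(u)$ the family of
cells with label $u$. Almost every $y\in\cy$ lies in exactly one cell of
each level $k$; denote its label by $v_k(y)$. Since $\cx$ is complete, we
can define
$$
\pi(y):=\lim_{k\to\infty}v_k(y),
$$
with $\pi:=x_0$ on the exceptional null set. By \eqref{near},
$d(v_k(y),\pi(y))\le3\dz^k$.

On a cell $R\in\cR(u)$ with normalized measure, the subsequent labels form
the downward chain started at $u$, by Lemma \ref{cells}(ii). Recall that
$\sigma_u=\sum_{v\in\cv_l}q(u,v)\sigma_v$, where $\sigma_v\mu$ is a
probability measure concentrated within $3\dz^l$ of $v$. Letting
$l\to\infty$, we see that the law of $\pi$ on $R$ is $\sigma_u\mu$. That is,
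\begin{equation}\label{push}
E\chi_R=\nu(R)\sigma_u,\qquad \la Jf\ra_R=f_u\qquad\text{for }R\in\cR(u).
\end{equation}
By Proposition \ref{spl}(iv),
\begin{equation}\label{mass}
\sum_{R\in\cR(u)}\nu(R)=\lim_{j\to-\infty}m_{o_j}q(o_j,u)=m_u .
\end{equation}
Hence $\pi_*\nu=\sum_{u\in\cv_k}s_u\mu=\mu$, so $\pi$ is measure preserving.

Every ball $B\subset\cy$ lies in some $Y_k$. Let $R(B)$ be the cell of
highest level containing $B$.

\begin{lemma}\label{ball}
Let $B\subset\cy$ be a ball of radius $r$, and let $R(B)$ have label
$u\in\cv_k$.

{\rm(i)} We have $E\chi_B\ls\nu(B)m_u^{-1}\chi_{B_u}$.

{\rm(ii)} For each $\ez\in(0,1]$ there is $\gz>0$, independent of $B$, with
the following property. If $\zeta$ vanishes outside $B$, $|\zeta|\le1$ and
$|\zeta(y)-\zeta(y')|\le[d(y,y')/r]^\ez$, then $E\zeta$ has a continuous
version satisfying
$$
|E\zeta(x)-E\zeta(x')|\ls\nu(B)m_u^{-1}[d(x,x')/\dz^k]^\gz .
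$$
\end{lemma}

\begin{proof}
Let $Q$ be a grandchild of $R(B)$ which meets $B$. The parent of $Q$ does
not contain $B$, so \eqref{whit} gives $\ell_Q\le2r$. These cells $Q$ are
therefore disjoint subsets of $3B$ which cover almost all of $B$. By
\eqref{push}, $E\chi_Q\ls\nu(Q)m_u^{-1}\chi_{B_u}$, and (i) follows.

For (ii), fix such a $Q$, with label $u'$. Expanding in differences of
averages, write $\zeta\chi_Q=\sum_{n\ge0}\zeta_n$, where $\zeta_n$ is
constant on the cells $n$ levels below $Q$. Since sizes at least halve at
each level, $|\zeta_n|\ls2^{-n\ez}$. Among these cells, those with label $v$
have total measure $q(u',v)\nu(Q)\le m_v\nu(Q)/m_{u'}$. So \eqref{push}
gives
$$
E\zeta_n=\sum_{v\in\cv_{k+2+n}}c_vs_v\qquad\text{with}\qquad
|c_v|\ls2^{-n\ez}\nu(Q)/m_u .
$$
The splines of one level have bounded overlap. Hence, for $\gz\le\eta$,
Proposition \ref{spl}(iii) yields
$$
|E\zeta_n(x)-E\zeta_n(x')|\ls
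2^{-n\ez}\dz^{-n\gz}\nu(Q)m_u^{-1}[d(x,x')/\dz^k]^\gz .
$$
Choose $\gz$ with $\dz^\gz>2^{-\ez}$, and sum over $n$ and $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i) and (ii)]
The first assertion of (i) is Lemma \ref{ball}(i), with $B':=B_u$. For the
second, let $B'=B(z,r)$ with $\dz^{k+1}<2r\le\dz^k$, and put $u:=u_k(z)$.
Take $R\in\cR(u)$ and $B:=B(y_R,2\ell_R)$. By Proposition \ref{spl}(ii) and
\eqref{push},
$$\la h\ra_{B'}\ls h_u=\la Jh\ra_R\ls\la Jh\ra_B .$$
The consequences follow by taking for $h$ the functions $|f|$, $|b-c|$,
powers of $w$, characteristic functions of level sets of $w$, and quadratic
forms of $W^{\pm1}$.

By Lemma \ref{ball}(i), $E$ maps each atom to a bounded multiple of an atom.
It remains to treat $J$. Let $f$ be an atom supported in $B(z,r)$, where
$\dz^{k+1}<r\le\dz^k$. For $j\le k$, let
$F_j:=\sum_{R\in\cR_j}\la Jf\ra_R\chi_R$. By \eqref{push}, the cancellation
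of $f$ and Proposition \ref{spl}(iii),
$$|F_j|\ls\dz^{(k-j)\eta}\dz^{-jD}.$$
Let $U_j$ be the union of the cells of level $j$ whose label $u$ satisfies
$B_u\cap B(z,r)\ne\emptyset$. By \eqref{mass}, $\nu(U_j)\ls\dz^{jD}$, and
$Jf$ vanishes almost everywhere outside $U_j$. Thus, in $L^1(\cy)$,
$$
Jf=(Jf-F_k)+\sum_{j<k}(F_{j+1}-F_j).
$$
Give the first term the index $k$. The term with index $j$ is supported in
$U_j$, has integral zero on each cell of level $j$, and is
$O(\dz^{(k-j)\eta}\dz^{-jD})$. Each cell lies in a ball of comparable
measure, so this term has norm $O(\dz^{(k-j)\eta})$ in $\hon(\cy)$. Hence
$\|Jf\|_{\hon(\cy)}\ls1$. Since $J$ and $E$ are bounded on $L^1$, these
estimates on atoms prove (ii).
\end{proof}

\section{$L^2(\cy)$ Estimates for Model Operators}\label{s4}

For $R\in\cR(u)$ and $\oz\in\Omega_n(u)$, let $R_\oz$ be the subset of $R$
on which the next $n$ labels follow $\oz$. Then $\nu(R_\oz)=q(\oz)\nu(R)$.
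The next lemma replaces $\chi_{R_\oz}$ by a H\"older continuous function
that has the same integral against every function of the labels.

\begin{lemma}\label{smooth}
There are $\rho\in(0,1)$ and functions $\Theta_{R,\oz}\ge0$, vanishing
outside $R_\oz$, with the following properties.

{\rm(i)} If $\Phi$ is a measurable function of the labels
$\{v_k\}_{k\in\zz}$ and is integrable on $R$, then
$\int\Theta_{R,\oz}\Phi\,d\nu=\int_{R_\oz}\Phi\,d\nu$.

{\rm(ii)} For a function $\vz$ on $\Omega_n(u)$, put
$\Lambda_R\vz:=\sum_\oz\vz(\oz)\Theta_{R,\oz}$. Then, for $\gz\in(0,1/2]$,
$$
|\Lambda_R\vz|\ls\|\vz\|_\infty,\qquad
|\Lambda_R\vz(y)-\Lambda_R\vz(y')|\ls\|\vz\|_\infty
\left[\frac{d(y,y')}{\rho^n\ell_R}\right]^\gz .
$$
\end{lemma}

\begin{proof}
For $y\in R_\oz$, let $R=R_0\supset R_1\supset\dots\supset R_n$ be the cells
containing $y$. Fix $R_j$. All its children with label $\oz_{j+1}$ meet
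$R_\oz$ in the same proportion, and together they have measure
$\gs\nu(R_j)$. So Lemma \ref{cells}(i) shows that the average of
$\log(\ell_{R_j}/\ell_{R_{j+1}})$ over $R_j\cap R_\oz$ is at most a constant
$C_2$. Therefore the average of $\log(\ell_R/\ell_{R_n})$ over $R_\oz$ is at
most $C_2n$.

Let $\rho:=e^{-2C_2}$. Consider the cells $Q\subset R_\oz$ which lie $n$
levels below $R$ and have $\ell_Q\ge\rho^n\ell_R$. By the Chebyshev
inequality, they cover at least half of $R_\oz$. Summing over these cells,
define
$$
\Theta_{R,\oz}:=\frac{\nu(R_\oz)}{\sum_Q\nu(Q)}\sum_Q\theta_Q .
$$
The cells $Q$, for all $\oz\in\Omega_n(u)$ together, are disjoint. So (ii)
follows from Lemma \ref{cut}.

The average of $\Phi$ over a cell depends only on the labels of that cell
and of its ancestors. By Lemma \ref{cells}(ii), this gives
$\int\theta_Q\Phi\,d\nu=\int_Q\Phi\,d\nu$. For the same reason,
$\la\Phi\ra_Q=\la\Phi\ra_{R_\oz}$ for each of the cells $Q$. This proves
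(i).
\end{proof}

Since $\pi$ is a function of the labels, Lemma \ref{smooth}(i) and
\eqref{push} give
\begin{equation}\label{exact}
\la\Lambda_R\vz,Jf\ra=\nu(R)[\vz,f]_u\qquad\text{for }R\in\cR(u).
\end{equation}
In particular, $\Lambda_R\vz$ has integral zero if $\vz$ has mean zero.

\begin{definition}\label{array}
Non-negative numbers $\{b_u\}$ form a \emph{Carleson sequence} if
$\sum_vq(u,v)b_v^2\le1$ for every $u$, where $v$ runs over all nodes of
level at least that of $u$. An \emph{array} is a family $a=\{a_{u,n}\}$,
indexed by the nodes $u$ and by $n\ge1$, of functions on
$\Omega_n(u)\times\Omega_n(u)$. It is
\begin{itemize}
\item of \emph{type I} if $|a_{u,n}|\le\dz^{n\ez}$ and $a_{u,n}$ has mean
zero in each variable;
\item of \emph{type II} if $a_{u,n}=0$ for $n>3$, $|a_{u,n}|\le b_u$ for a
Carleson sequence, and $a_{u,n}$ has mean zero in the first variable;
\item of \emph{type III} if it is the transpose of an array of type II.
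\end{itemize}
An \emph{$\ez$-array with bound $A$} is $A$ times a sum of three arrays, one
of each type.
\end{definition}

Given an array $a$ and $R\in\cR(u)$, let $K_{R,n}$ be the integral operator
with kernel
$$
K_{R,n}(y,z):=\frac1{\nu(R)}\sum_{\oz,\oz'\in\Omega_n(u)}
a_{u,n}(\oz,\oz')\Theta_{R,\oz}(y)\Theta_{R,\oz'}(z).
$$
We also write $(a_{u,n}f)(\oz):=[a_{u,n}(\oz,\cdot),f]_u$.

\begin{proposition}\label{model}
Let $a$ be an $\ez$-array with bound $1$, and let $\gz\in(0,1/2]$ satisfy
$\rho^\gz>\dz^\ez$. For every $F\in L^2(\cy)$, the series
$S_aF:=\sum_{R,n}K_{R,n}F$ converges unconditionally in $L^2(\cy)$, and
$\|S_a\|_{\cz_\gz(\cy)}\ls1$. For $f,g\in L^2(\cx)$,
\begin{equation}\label{form}
S_aJf=\sum_{u,n}\sum_{R\in\cR(u)}\Lambda_R(a_{u,n}f),\qquad
\la S_aJf,Jg\ra=\sum_{u,n}m_u[a_{u,n}f,g]_u .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $a$ is of one type. Let $K_R:=\sum_nc_{R,n}K_{R,n}$,
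where $|c_{R,n}|\le1$. When either variable is fixed, $\nu(R)K_{R,n}$ has
the form $\Lambda_R\vz$ with $\|\vz\|_\infty\ls\dz^{n\ez}$. By Lemma
\ref{smooth}(ii) and the choice of $\gz$, the kernel $K_R$ vanishes outside
$R\times R$ and
\begin{equation}\label{KR}
|K_R(y,z)|\ls\frac1{\nu(R)},\qquad
|K_R(y,z)-K_R(y',z)|\ls\frac1{\nu(R)}
\left[\frac{d(y,y')}{\ell_R}\right]^\gz ,
\end{equation}
and the same holds for its transpose.

Suppose that $d(y,y')\le d(y,z)/2$. Then $K_R(y,z)$ and $K_R(y',z)$ both
vanish unless $z\in R$ and $\ell_R\ge d(y,z)/2$. The sizes of the cells
containing $z$ at least halve at each level. So $\sum_RK_R$ converges
absolutely off the diagonal and satisfies the kernel estimates of Definition
\ref{d2} with exponent $\gz$.

We next show that $\sum_RK_R$ has norm $O(1)$ on $L^2(\cy)$ whenever only
finitely many $c_{R,n}$ are non-zero.

\emph{Type I.} Let $A_j$ be the sum of the $K_R$ with
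$2^{-j-1}<\ell_R\le2^{-j}$. These cells are disjoint. The kernel of $A_j$ is
$O(2^{jD'})$ and vanishes when $d(y,z)>2^{-j}$. In each variable, it is
$\gz$-H\"older at scale $2^{-j}$ and has integral zero by \eqref{exact}. The
Schur test gives $\|A_i^*A_j\|+\|A_iA_j^*\|\ls2^{-\gz|i-j|}$, and the
Cotlar--Stein lemma gives the required bound.

\emph{Type II.} Suppose that each $\psi_R$ vanishes outside $R$, has
integral zero, is bounded by $1$ and is $\gz$-H\"older at scale $\ell_R$.
The preceding argument applies to the kernels
$\psi_R(y)\overline{\psi_R(z)}/\nu(R)$. By duality, it gives
$$\Big\|\sum_Rt_R\psi_R\Big\|_{L^2(\cy)}^2\ls\sum_R|t_R|^2\nu(R).$$
Write $b_R:=b_u$ for $R\in\cR(u)$. The bounds \eqref{KR} now hold with the
extra factor $b_R$. Hence $K_RF=t_R\psi_R$ with $|t_R|\ls b_R\la|F|\ra_R$.
Moreover, summing over $R$ and its descendants,
$$
\sum_{R'\subset R}b_{R'}^2\nu(R')=\nu(R)\sum_vq(u,v)b_v^2\le\nu(R).
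$$
The Carleson embedding theorem for the nested family of cells now gives
$\sum_R|t_R|^2\nu(R)\ls\|F\|_{L^2(\cy)}^2$.

\emph{Type III} follows by transposition.

These uniform bounds imply unconditional convergence, and hence
$\|S_a\|_{\cz_\gz}\ls1$. Finally, \eqref{form} follows from \eqref{exact}
and \eqref{mass}.
\end{proof}

\section{Transference of Calder\'on--Zygmund Operators}\label{s5}

We first show that every Calder\'on--Zygmund operator on $\cx$ is a
compression of a model operator.

\begin{proposition}\label{rep}
Let $\|T\|_{\cz_\ez(\cx)}\le1$. Then $T=ES_aJ$ for an $\ez$-array $a$ with
bound $O(1)$. The terms of $a$ with $n\ge2$ come from type I, and those with
$n=1$ from types II and III. Moreover, $a_{u,n}(\oz,\oz')$ depends on $\oz$
only through $(\oz_1,\oz_{n-1},\oz_n)$.
\end{proposition}

\begin{proof}
Let $f,g\in L^2(\cx)$. For $v\in\cv_{k+1}$, put
$\widetilde s_v:=\sum_{u\in\cv_k}q(u,v)s_u$, so that
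$P_kg=\sum_vg_v\widetilde s_v$. By Lemma \ref{frame}, $\la Tf,g\ra$ is the
sum over $k\in\zz$ of
\begin{align}\label{tele}
&\la TP_{k+1}f,P_{k+1}g\ra-\la TP_kf,P_kg\ra\\
&\quad=\sum_em_e\la g,h_e\ra\sum_v\la Ts_v,h_e\ra f_v
+\sum_em_e\la f,h_e\ra\sum_v\la T^t\widetilde s_v,h_e\ra g_v .\nonumber
\end{align}
Here $e$ has level $k$, $v\in\cv_{k+1}$, and $T^t$ is the transpose of $T$.
Both $\{s_v\}$ and $\{\widetilde s_v\}$ are non-negative partitions of
unity, with supports within $O(\dz^k)$ of $v$. We use nothing else about
them, so it suffices to treat the first sum. The second then contributes the
transpose of an array of the same form.

\emph{Step 1: the coefficients.} Fix $e=(\alpha,\beta)$ of level $k$, and
let $T_{e,v}:=\la Ts_v,h_e\ra$. We use the $L^2$ bound of $T$ when
$d(v,\alpha)\ls\dz^k$, and otherwise the smoothness of the kernel and
$\int h_e\,d\mu=0$. This gives
\begin{equation}\label{coef}
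|T_{e,v}|\ls[1+d(v,\alpha)/\dz^k]^{-D-\ez}.
\end{equation}
For the same reasons, $T^th_e$ is integrable, and
$b_e:=\sum_vT_{e,v}=\int T^th_e\,d\mu$. If $u\in\cv_j$ and $q(u,\alpha)>0$,
then the smoothness of the kernel gives
$$
b_e=\la T\chi_{B(u,20\dz^j)},h_e\ra+O(\dz^{(k-j)\ez}).
$$
By Lemma \ref{frame}, the sum of $m_e|b_e|^2$ over all such edges, of all
levels $k\ge j$, is $O(m_u)$. Since $q(u,\alpha)\ls m_e/m_u$, the numbers
$b_\alpha:=\sum_\beta|b_{(\alpha,\beta)}|$ are a bounded multiple of a
Carleson sequence.

\emph{Step 2: the input.} For $n\ge0$, let $u^n:=u_{k-n}(\alpha)$, so that
$u^0=\alpha$. Put $\Gamma_0:=\emptyset$ and, for $n\ge1$,
$$
\Gamma_n:=\{v\in\cv_{k+1}:\ d(v,\alpha)\le\dz^{k-n}/2\},\qquad
\tau_n:=\sum_{v\notin\Gamma_{n-1}}T_{e,v}.
$$
Define functions on $\Omega_{n+1}(u^n)$ by $\vz_{e,0}:=b_e$ and, for
$n\ge1$,
$$
\vz_{e,n}(\oz):=\sum_{v\in\Gamma_n\setminus\Gamma_{n-1}}T_{e,v}
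\left[\frac{\chi_{\{\oz_{n+1}=v\}}}{q(u^n,v)}-1\right]
-\tau_n\left[\frac{\chi_{\{\oz_1=u^{n-1}\}}}{q(u^n,u^{n-1})}-1\right].
$$
By Lemma \ref{couple}(i), $q(u^n,v)\gs\dz^{nD}$ for $v\in\Gamma_n$, and
$q(u^n,u^{n-1})\gs1$. By \eqref{coef}, $|T_{e,v}|\ls\dz^{n(D+\ez)}$ outside
$\Gamma_{n-1}$, and $\sum_{v\notin\Gamma_{n-1}}|T_{e,v}|\ls\dz^{n\ez}$.
Thus, for $n\ge1$, $|\vz_{e,n}|\ls\dz^{n\ez}$ and $\vz_{e,n}$ has mean zero.

For $v\in\Gamma_n\setminus\Gamma_{n-1}$, write
$$
f_v=f_\alpha+\sum_{j=1}^n(f_{u^j}-f_{u^{j-1}})+(f_v-f_{u^n}).
$$
The averages of $f$ at levels up to $k+1$ are bounded, so we may rearrange.
By \eqref{ind}, we obtain
\begin{equation}\label{in}
\sum_vT_{e,v}f_v=\sum_{n\ge0}[\vz_{e,n},f]_{u^n}.
\end{equation}

\emph{Step 3: the output.} On $\Omega_{n+1}(u^n)$, let
$$
\psi_{e,n}(\oz):=\frac{\chi_{\{\oz_n=\alpha\}}}{p(u^n|\alpha)}
\left[\chi_{\{\oz_{n+1}=\beta\}}-q(\alpha,\beta)\right].
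$$
This function has mean zero and is bounded by $N$, by Lemma
\ref{couple}(i). Since $m_{u^n}q(u^n,\alpha)=p(u^n|\alpha)m_\alpha$,
\begin{equation}\label{out}
m_{u^n}[\psi_{e,n},g]_{u^n}=m_e\la g,h_e\ra .
\end{equation}

Now define
$$
a_{u,n+1}(\oz,\oz'):=\sum_{e:\ u^n=u}\psi_{e,n}(\oz)\vz_{e,n}(\oz').
$$
For fixed $\oz$, only the boundedly many edges with $\alpha=\oz_n$
contribute. Up to a bounded factor, the terms with $n\ge1$ thus form an
array of type I, and those with $n=0$ an array of type II. This remains true
if the summands are multiplied by arbitrary numbers of modulus at most $1$.
So Proposition \ref{model} shows that
$$\sum_{e,n}m_{u^n}[\psi_{e,n},g]_{u^n}[\vz_{e,n},f]_{u^n}$$
converges absolutely and equals $\la S_aJf,Jg\ra$. By \eqref{in} and
\eqref{out}, it also equals the total of the first sums in \eqref{tele}.

Finally, $\psi_{e,n}$ depends only on $(\oz_n,\oz_{n+1})$, and $\vz_{e,n}$
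only on $(\oz_1,\oz_{n+1})$. This gives the last assertion, for this array
and for its transpose.
\end{proof}

\begin{proposition}\label{comp}
For each $\ez\in(0,1]$ there is $\gz>0$ such that
$\|ESJ\|_{\cz_\gz(\cx)}\ls\|S\|_{\cz_\ez(\cy)}$ for all $S\in\cz_\ez(\cy)$.
\end{proposition}

\begin{proof}
Let $\|S\|_{\cz_\ez}\le1$, and let $K$ be the kernel of $S$. The $L^2$ bound
for $ESJ$ is clear. Take a non-negative Lipschitz partition of unity adapted
to the regions $d(y,z)\sim2^{-j}$ and, for each $j$, another one in $y$ at
scale $2^{-j}$. This gives $K=\sum_BK_B$ and $|K|=\sum_B|K_B|$, where the
balls $B$ have radii $r_B=2^{3-j}$ and those of one radius have bounded
overlap. Each $K_B$ vanishes outside $B\times B$, and $\nu(B)K_B$ is bounded
and $\ez$-H\"older at scale $r_B$ in each variable, uniformly in $B$.

We claim that, for every cell $R$,
\begin{equation}\label{pack}
\sum_{B:\ R(B)=R}\nu(B)\ls\nu(R).
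\end{equation}
Consider the $y\in R$ for which $B(y,t\ell_R)$ lies in no child of $R$. They
form a set of measure $O(t^{\lambda/2}\nu(R))$. To see this, apply Lemma
\ref{cells}(i) to the children of size less than $\sqrt t\,\ell_R$, and
\eqref{block} to the others. If $R(B)=R$, then $r_B\ls\ell_R$, and $B$ lies
in this set with $t=2r_B/\ell_R$. Summing over the radii proves
\eqref{pack}.

Let $R(B)$ have label $u\in\cv_k$. Apply $E$ to $K_B$ in one variable and
then in the other, taking continuous versions. By Lemma \ref{ball}, the
resulting kernel $k_B$ vanishes outside $B_u\times B_u$, and
$m_u^2k_B/\nu(B)$ is uniformly bounded and $\gz$-H\"older at scale $\dz^k$
in each variable. Let $k_u$ be the sum of the $k_B$ with $R(B)\in\cR(u)$. By
\eqref{pack} and \eqref{mass}, $m_uk_u$ is uniformly bounded and
$\gz$-H\"older at scale $\dz^k$. Hence $\sum_uk_u$ satisfies the kernel
estimates of Definition \ref{d2}.

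Let $f,g\in L^2(\cx)$ have disjoint compact supports. The same size
estimates give
$$
\iint|K(y,z)Jf(z)Jg(y)|\,d\nu(z)\,d\nu(y)
\ls\sum_u\frac1{m_u}\int_{B_u}|f|\,d\mu\int_{B_u}|g|\,d\mu<\infty .
$$
The functions $Jf$ and $Jg$ live on disjoint Borel sets. Exhausting these by
compact sets, we see that $\la SJf,Jg\ra$ is given by the kernel $K$. Thus
$\sum_uk_u$ is the kernel of $ESJ$.
\end{proof}

For part (iv), we disintegrate $\nu=\int\nu_x\,d\mu(x)$. Here $\nu_x$ is a
probability measure carried by $\pi^{-1}(x)$, and $EF(x)=\int F\,d\nu_x$. We
need $SJf$ to be as large as its average on a fixed proportion of almost
every fiber. To achieve this, we add a random operator which is as large as
the fluctuation of $SJf$ on the fiber.

\begin{proposition}\label{fiber}
Let $\|T\|_{\cz_\ez(\cx)}\le1$. There are $\gz,c>0$, independent of $T$, and
operators $S^\xi$, indexed by a sequence $\xi$ of independent random signs,
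such that $\|S^\xi\|_{\cz_\gz(\cy)}\ls1$ and, for every $f\in L^2(\cx)$ and
almost every $x$,
\begin{equation}\label{fib}
({\mathbb P}\otimes\nu_x)\left(|S^\xi Jf|\ge c|Tf(x)|\right)\ge c .
\end{equation}
\end{proposition}

\begin{proof}
Let $a$ be the array of Proposition \ref{rep}. An \emph{index} is a triple
$i=(u,n,\tau)$, where $\tau=(\tau_1,\tau_2,\tau_3)$ equals
$(\oz_1,\oz_{n-1},\oz_n)$ for some $\oz\in\Omega_n(u)$. Put
$c_i:=(a_{u,n}f)(\oz)$, which depends only on $i$. Let $A_{k,n}(x)$ be the
largest $|c_i|$ over the indices $i=(u,n,\tau)$ with $u\in\cv_k$ and
$d(\tau_3,x)\le3\dz^{k+n}$. Set
$$
\Sigma(x):=\Big[\sum_{k,n}n^4A_{k,n}(x)^2\Big]^{1/2}.
$$

\emph{Step 1: the fluctuation of $S_aJf$.} We show that, for almost every
$x$,
\begin{equation}\label{var}
\|S_aJf-Tf(x)\|_{L^2(\nu_x)}\ls\Sigma(x).
\end{equation}
By \eqref{push} and \eqref{mass},
$$
\nu_x\big((v_k,\dots,v_{k+n})=\oz\big)
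=s_{\oz_n}(x)\prod_{j=1}^np(\oz_{j-1}|\oz_j).
$$
So, under $\nu_x$, the labels form the upward chain, and
$d(v_k,x)\le3\dz^k$.

Let $\Theta_{k,n}$ be the sum of the $\Theta_{R,\oz}$ over all $R\in\cR_k$
and all paths $\oz$ of length $n$. Then $0\le\Theta_{k,n}\ls1$. Apply Lemma
\ref{smooth}(i) to $\Phi\cdot Jh$, with $h$ an arbitrary bounded function.
We find that, for almost every $x$,
\begin{equation}\label{neutral}
\int Z\Phi\,\Theta_{k,n}\,d\nu_x=\int Z\Phi\,d\nu_x
\end{equation}
whenever $\Phi$ is a function of finitely many labels and $Z$ is bounded and
constant on the cells of level $k$.

By \eqref{form}, $S_aJf=\sum_{k,n}Z_{k,n}$, where
$$
Z_{k,n}:=G_{k,n}\Theta_{k,n},\qquad
G_{k,n}:=(a_{v_k,n}f)(v_k,\dots,v_{k+n}).
$$
We have $|G_{k,n}|\le A_{k,n}(x)$ almost everywhere for $\nu_x$. Also,
$Z_{k,n}$ is constant on the cells of level $k+n+1$. If $l>k+n$, two
applications of \eqref{neutral} show that $Z_{k,n}$ and $Z_{l,n}$ have the
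same covariance under $\nu_x$ as $G_{k,n}$ and $G_{l,n}$. By the Markov
property and Lemma \ref{couple}(ii) with $z=x$, this covariance is
$$O\big((1-1/N)^{l-k-n}A_{k,n}(x)A_{l,n}(x)\big).$$
For $|l-k|\le n$, the covariance is $O(A_{k,n}(x)A_{l,n}(x))$. Hence any
finite sum of the $Z_{k,n}$ with fixed $n$ has variance
$O(n\sum_kA_{k,n}(x)^2)$. By the Minkowski and Cauchy--Schwarz inequalities,
any finite sum over $(k,n)$ has variance $O(\Sigma(x)^2)$. A subsequence of
the partial sums converges to $S_aJf$ in $L^2(\nu_x)$ for almost every $x$.
Since $ES_aJf=Tf$, this proves \eqref{var}.

\emph{Step 2: the random operator.} Fix a child $v^*$ of each node $v$.
Given $i=(u,n,\tau)$ with $u\in\cv_k$, let $u^+:=u_{k-1}(u)$, which is a
parent of $u$. On $\Omega_{n+2}(u^+)$, define
\begin{align*}
\vz_i(\oz)&:=\frac{\chi_{\{\oz_1=u\}}}{q(u^+,u)}\,
a_{u,n}\big(\tau,(\oz_1,\dots,\oz_{n+1})\big),\\
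\psi_i(\oz)&:=\chi_{\{d(\oz_{n+1},\tau_3)\le6\dz^{k+n}\}}
\left[\chi_{\{\oz_{n+2}=\oz_{n+1}^*\}}-q(\oz_{n+1},\oz_{n+1}^*)\right].
\end{align*}
Then $[\vz_i,f]_{u^+}=c_i$, and $\psi_i$ has mean zero. The last bracket has
modulus $\sim1$, because $1\ls q(v,v^*)\le1/2$. For signs $\xi_i$, define
$$
a^\xi_{v,n+2}(\oz,\oz'):=
\sum_{i=(u,n,\tau):\ u^+=v}\xi_in^2\psi_i(\oz)\vz_i(\oz'),
$$
and $a^\xi_{v,1}:=0$, $a^\xi_{v,2}:=0$.

For fixed $\oz$, boundedly many indices contribute. Indeed, $u$ is a child
of $v$, $\tau_1$ is a child of $u$, $\tau_3$ is near $\oz_{n+1}$, and
$\tau_2$ is a parent of $\tau_3$. For $n\ge2$, the function $\vz_i$ has mean
zero and $n^2|\vz_i|\ls\dz^{n\ez/2}$. For $n=1$, we have $|\vz_i|\ls b_u$
for a Carleson sequence, and the sums of $b_u$ over the children $u$ of $v$
are again a bounded multiple of a Carleson sequence. Thus $a^\xi$ is an
$(\ez/2)$-array with bound $O(1)$.

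Put $S^\xi:=S_a+S_{a^\xi}$. By Proposition \ref{model},
$\|S^\xi\|_{\cz_\gz}\ls1$ for some $\gz>0$, and
$$
S^\xi Jf=S_aJf+\sum_i\xi_in^2c_i\Psi_i,\qquad
\Psi_i:=\sum_{R\in\cR(u^+)}\Lambda_R\psi_i .
$$
The same bounds hold if some $\xi_i$ are replaced by $0$, so the series
converges unconditionally. Averaging over the signs shows that
$\Delta:=(\sum_in^4|c_i\Psi_i|^2)^{1/2}$ belongs to $L^2(\cy)$.

\emph{Step 3: a lower bound for $\Delta$.} Fix $x$, $k$ and $n$, and let $i$
attain the maximum in $A_{k,n}(x)$. Then $d(x,u)\le6\dz^k<\dz^{k-1}/2$, so
$$\nu_x(v_{k-1}=u^+)=s_{u^+}(x)\ge1/N.$$
On this event, $d(v_{k+n},\tau_3)\le6\dz^{k+n}$, and hence
$|\Psi_i|\gs\Theta_{k-1,n+2}$. By \eqref{neutral}, the integral of the
bounded function $\Theta_{k-1,n+2}$ over this event is at least $1/N$. So
there is a set $U_{k,n}$ with $\nu_x(U_{k,n})\gs1$ on which $|\Psi_i|\gs1$.

The function $V:=\sum_{k,n}n^4A_{k,n}(x)^2\chi_{U_{k,n}}$ therefore
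satisfies
$$
V\ls\Delta^2,\qquad V\le\Sigma(x)^2,\qquad\int V\,d\nu_x\gs\Sigma(x)^2 .
$$
It follows that $\Sigma(x)<\infty$ almost everywhere, and that
$\Delta\gs\Sigma(x)$ on a set of $\nu_x$-measure $\gs1$.

\emph{Step 4: conclusion.} If $|Tf(x)|$ exceeds a large multiple of
$\Sigma(x)$, then \eqref{var} and the Chebyshev inequality give
$|S_aJf|\ge|Tf(x)|/2$ on a set of $\nu_x$-measure at least $1/2$. Otherwise
Step 3 applies. In both cases,
$$(|S_aJf|^2+\Delta^2)^{1/2}\gs|Tf(x)|$$
on a set of $\nu_x$-measure $\gs1$. At almost every point of $\cy$, the left
side is the $L^2({\mathbb P})$ norm of $S^\xi Jf$. By the Khintchine
inequality, it is comparable to the $L^4({\mathbb P})$ norm. The
Paley--Zygmund inequality and the Fubini theorem now give \eqref{fib}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Parts (i) and (ii) were proved in Section \ref{s3}. Part (iii) follows from
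Propositions \ref{model}, \ref{rep} and \ref{comp}. We take for $\gz$ the
smallest of the exponents obtained.

For (iv), observe that, for almost every $x$, \eqref{fib} holds
simultaneously for all linear combinations of $f_1,\dots,f_m$ with complex
rational coefficients. The inequality defining the event is not strict, so
\eqref{fib} extends to all complex coefficients by a limit. Take the
coefficients $g_j(x)$, and note that $Jg_j=g_j(x)$ almost everywhere for
$\nu_x$. If $|\sum_jg_j(x)Tf_j(x)|>t$, we obtain
$$
({\mathbb P}\otimes\nu_x)
\Big(\Big|\sum_jJg_j\cdot S^\xi Jf_j\Big|>ct\Big)\ge c .
$$
Integrating against $w(x)\,d\mu(x)$ proves (iv).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Take $\cy=\rr$. Since $EJf=f$, part (ii) gives
$\|f\|_{\hon(\cx)}\sim\|Jf\|_{\hon(\rr)}$. The latter is comparable to
$\|Jf\|_{L^1}+\|HJf\|_{L^1}$ (see \cite{cw77}). The second assertion follows
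from part (i), because the $A_2$ and Helson--Szeg\H{o} conditions are
equivalent on $\rr$ (see \cite{hmw}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
On $\rr$, the estimates \eqref{e1}, \eqref{e2}, \eqref{e3} and \eqref{e4}
hold for every Calder\'on--Zygmund operator. They are proved in \cite{nptv},
\cite{lop}, \cite{liop} and \cite{k13}, respectively. Their constants are
bounded on bounded subsets of the Banach space $\cz_\gz(\rr)$. This is
automatic by the Baire category theorem, since each left side is a lower
semicontinuous quasi-seminorm of the operator.

Apply Theorem \ref{main} with $\cy=\rr$. By (iii), \eqref{mod} and (i),
$$
\|Tf\|_{L^2(W)}\le\|SJf\|_{L^2(JW)}
\ls[JW]_{A_2}^{3/2}\|Jf\|_{L^2(JW)}\ls[W]_{A_2}^{3/2}\|f\|_{L^2(W)}.
$$
By (iv), for every weight $w$,
\begin{equation}\label{weak}
\Big\|\sum_jg_jTf_j\Big\|_{L^{1,\infty}(w)}\ls\sup_\xi
\Big\|\sum_jJg_j\cdot S^\xi Jf_j\Big\|_{L^{1,\infty}(Jw)}.
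\end{equation}
Apply this to $Tf$, $v^{-1}Tf$ and $bTf-T(bf)$, with the weights $w$, $wv$
and $1$. Together with (i) and (ii), it gives \eqref{e2}, \eqref{e3} and
\eqref{e4}.

For the lower bounds, we use the following results on the line. For large
$t$, there is a $2\times2$ matrix weight with $[W]_{A_2}\le t$ and
$\|H\|_{L^2(W)\to L^2(W)}\gs t^{3/2}$, by \cite[Theorem 1.1]{dptv}. There is
also a weight with $[w]_{A_1}\le t$ and
$\|H\|_{L^1(w)\to L^{1,\infty}(w)}\gs t\log t$, by \cite[Theorem 1.1]{lno}.
Now apply Theorem \ref{main} in the opposite direction, with
$\pi:\cx\to\rr$ and $T=H$. The weights $JW$ and $Jw$ on $\cx$ have constants
$O(t)$. Since $H=ESJ$, the norm of $S$ on $L^2(JW)$ is $\gs t^{3/2}$. By
\eqref{weak}, some $S^\xi$ has norm $\gs t\log t$ from $L^1(Jw)$ to
$L^{1,\infty}(Jw)$. Rescaling $t$ and $S^\xi$ by constants completes the
proof.
\end{proof}

\end{document}
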